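\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Sp}{\mathbb S^2}
\newcommand{\ve}{\varepsilon}
\newcommand{\e}{\mathbf e}
\newcommand{\pa}{\partial}
\newcommand{\la}{\lessapprox}
\newcommand{\ls}{\lesssim_*}
\newcommand{\cH}{\mathcal H}
\newcommand{\cK}{\mathcal K}
\newcommand{\cC}{\mathcal C}
\newcommand{\cE}{\mathcal E}
\newcommand{\cP}{\mathcal P}
\newcommand{\cS}{\mathcal S}
\newcommand{\cA}{\mathcal A}
\newcommand{\cD}{\mathcal D}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\arccosh}{arccosh}

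\begin{document}
\title{Stable point singularities of the nematic liquid crystal flow\\ in dimension three}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We construct an open set of smooth initial data, with no symmetry, for which the simplified nematic liquid crystal flow in $\R^3$ blows up in finite time at exactly one point. The singularity is a neck pinch of a thin tube of harmonic spheres. It is of type II, with
$\|\nabla d(t)\|_\infty\approx (T-t)^{-1/2}|\log(T-t)|\exp\sqrt{|\log(T-t)|/2}$,
and the fluid velocity is unbounded as well. The result holds for all values of the physical parameters, and such data are dense in the energy norm.
\end{abstract}

\section{Introduction}

We study the Cauchy problem in $\R^3$ for the simplified Ericksen--Leslie system of Lin \cite{Lin},
\begin{equation}\label{lc}
\begin{cases}
u_t+u\cdot\nabla u-\mu\Delta u+\nabla\Pi=-\kappa(\nabla d)^T\tau,\qquad \dv u=0,\\
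d_t+u\cdot\nabla d=\gamma\tau,\qquad \tau:=\Delta d+|\nabla d|^2d .
\end{cases}
\end{equation}
Here $u$ is the velocity, $\Pi$ is the pressure, $d$ is the director, with values in $\Sp$, and $\mu,\kappa,\gamma$ are positive constants. The force $(\nabla d)^T\tau$ is the divergence of the Ericksen stress $\nabla d\odot\nabla d-\frac12|\nabla d|^2\mathbb I_3$. A \emph{smooth datum} is a pair with $\dv u=0$ such that $u$ and $d-d_\infty$ lie in every $H^s$, for some constant $d_\infty$. It generates a unique maximal smooth solution \cite{HW}. Global weak solutions were constructed in dimension two in \cite{LLW}, and in dimension three for hemisphere-valued directors in \cite{LW}.

Huang, Lin, Liu and Wang \cite{HLLW} gave two examples of finite time blow-up in dimension three. The first is axisymmetric. Its velocity is smooth, and its director is singular along a segment. The second is stable under perturbation: in a ball, every homotopically nontrivial datum of small energy blows up. That proof is by contradiction. It does not determine the singular set, the rate or the profile, or whether the velocity becomes singular.

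The singularities that have been described precisely fall into the following groups.
\begin{itemize}
\item[1.] For the harmonic map flow from the plane to $\Sp$, blow-up was found in \cite{CDY} and analyzed in \cite{RS,DPW}. It is stable among corotational maps, but appears to have codimension one among general maps \cite{BW,DPW}. Lai, Lin, Wang, Wei and Zhou \cite{LLWWZ} constructed planar singularities of this kind for \eqref{lc}.
\item[2.] For the harmonic map flow from three dimensions to $\Sp$, D\'avila, del Pino, Pesce and Wei \cite{DPPW} constructed rotationally symmetric solutions which blow up on a circle. Point singularities of axially symmetric flows are studied in \cite{BDP}.
\item[3.] For the target $\mathbb S^3$ there is a stable self-similar blow-up \cite{BDS}. For the supercritical heat equation, a point singularity formed by a collapsing tube was recently constructed in \cite{PMWZ}.
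\end{itemize}

To our knowledge, no singularity of \eqref{lc} has been described for an open set of data. This paper gives such a description. Write $x=(w,z)\in\C\times\R$, and let $\zeta=(d_1+id_2)/(1+d_3)$ be the stereographic coordinate on $\Sp$. Let $Q_{\lambda,X}$ be the harmonic map $\zeta=\lambda/(w-X)$, where $\lambda\in\C\setminus\{0\}$ and $X\in\C$. Put
$$\sigma(s)=\frac{\sqrt s}{|\log s|}\exp\Big(-\sqrt{\tfrac12|\log s|}\Big).$$

\begin{theorem}\label{main}
Let $\mu,\kappa,\gamma>0$, let $(\bar u,\bar d)$ be a smooth datum, and let $x_0\in\R^3$, $\delta>0$. There are a smooth $d_0$, with $d_0=\bar d$ outside $B_\delta(x_0)$ and $\|d_0-\bar d\|_{H^1}<\delta$, and a neighborhood $\mathcal U$ of $(\bar u,d_0)$ in $H^{10}\times H^{10}$, with the following property. For every smooth datum in $\mathcal U$, the solution of \eqref{lc} blows up at a time $T<\delta$, and there is $x_*\in B_\delta(x_0)$ such that:
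\begin{itemize}
\item[(a)] $u$, $d$ and their spatial derivatives stay bounded on compact subsets of $\R^3\setminus\{x_*\}$. The limit $d(T)$ is discontinuous at $x_*$.
\item[(b)] $C^{-1}\le\sigma(T-t)\|\nabla d(t)\|_{L^\infty}\le C$ for $t$ near $T$.
\item[(c)] There are $x(t)\to x_*$, $s(t)\approx\sigma(T-t)$ and rotations $O(t),O'(t)$ such that
$$O'(t)\,d\big(x(t)+s(t)O(t)x,\,t\big)\longrightarrow Q_{1,0}(w)\quad\text{in }C^1_{\rm loc}(\R^3).$$
\item[(d)] $\displaystyle\limsup_{t\uparrow T}\frac{T-t}{\sigma(T-t)}\|u(t)\|_{L^\infty}>0$. In particular, $u$ is unbounded.
\end{itemize}
If $\bar d$ is constant, then $d_0$ has Hopf invariant $\pm1$.
\end{theorem}

Omitting the fluid from the proof gives the following.

\begin{theorem}\label{hmf}
Theorem \ref{main}, without (d), holds for the harmonic map flow $d_t=\Delta d+|\nabla d|^2d$ from $\R^3$ to $\Sp$.
\end{theorem}

The solutions are close to $Q_{\lambda(z,t),X(z,t)}$. The complex scale $\lambda$ obeys a nonlocal equation whose leading part is
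$$\log(1/|\lambda|)\,(\lambda_t-\lambda_{zz})+\frac{\lambda_z^2}{2\lambda}\approx0 .$$
Blow-up means that $\lambda$ vanishes. This imposes two real conditions on the two variables $(z,t)$, which is why it can be stable here although it is not expected to be in the plane. The proof rests on three facts.
\begin{itemize}
\item[1)] At the parabolic scale, $\lambda\approx\ve(a+iz)$ with $a\approx|\log\ve|^{-2}$. The neck is only logarithmically short, so energy estimates suffice to justify the modulation equations. No monotonicity formula is needed.
\item[2)] The motion of the axis $X$ is strongly coupled to the fluid. It solves a heat equation with diffusivity of order $|\log\ve|$, and the tube straightens.
\item[3)] The slope $\ve$ is determined at first order in $1/|\log\ve|$, and the neck at second order. The neck follows a stable self-similar solution of $v_t-v_{zz}=\frac2{\sqrt\pi}\,\delta(z)\log v(0,t)$.
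\end{itemize}

\begin{remark}
a) For $\bar u=0$ and constant $\bar d$, our data have small energy and nontrivial topology, like those of the second example of \cite{HLLW}, though on $\R^3$ instead of a ball. We do not claim that all such data blow up in this way, and we do not continue the solution past $T$.

b) The map $d(T)$ consists of two thin tubes meeting at $x_*$. It resembles the degree zero singularities of Hardt, Lin and Poon \cite{HLP}; compare \cite{TZZ} for minimizers of the relaxed energy. The exponential factor in $\sigma$ also appears in the planar Keller--Segel system \cite{RS2}.

c) The iteration is an improvement of flatness in the spirit of Allard \cite{All}, around the line concentrations of \cite{Lin99}. Nonlocal equations for the scale of a bubble go back to \cite{BHK,DPW}.
\end{remark}

Rescaling time, we assume $\gamma=1$. Section 2 describes the structure of a thin tube. Section 3 derives the modulation equations and controls the axis. Section 4 analyzes the neck over one step in scale. Section 5 iterates this step and proves the theorems.

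\section{Thin tubes of harmonic spheres}

Throughout, $\ve>0$ is small and $\ell=|\log\ve|$. We use three kinds of inequality:
$$F\lesssim G:\ F\le CG,\qquad F\ls G:\ F\le C(\log\ell)^CG,\qquad F\la G:\ F\le\ell^CG .$$
The letter $c$ denotes a constant, positive when it is an exponent. Rescaling by $\rho$ means passing to $(\rho u,d)(\rho x,\rho^2t)$.

Let $r=|w|$, $\e=(0,0,1)$ and $\cC_L=\{r\le L,\ |z|\le L\}$. A \emph{slice} is a disc on which $z,t$ are fixed, and $\nabla_\perp$ is the gradient in $w$. Put
$$n=\tfrac12(d_1+id_2)=\frac{\zeta}{1+|\zeta|^2},\qquad p=d_z,\qquad q=d_{x_1}+d\times d_{x_2}.$$
Then $|\nabla_\perp d|^2=|q|^2+2j$, where $j$ is the Jacobian on the slice, and $q=0$ when $\zeta$ is meromorphic in $w$. The \emph{excess} on $\Omega\times I$ is
$$\cE=\sup_{I}\int_\Omega\big(|p|^2+|q|^2+|u|^2+|d-\e|^2\big)+\int_I\!\int_\Omega\big(|\tau|^2+|\nabla u|^2\big).$$

\begin{definition}\label{tube}
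A smooth solution is a \emph{tube} on $\cC_1\times I$, where $|I|\lesssim1$, if for some fixed $K$:
\begin{itemize}
\item[(i)] $|\nabla^id|+|\nabla^{i-1}u|\le(\ell^K/\ve)^i$ for $1\le i\le5$;
\item[(ii)] $\cE\le\ve^2\ell^K$;
\item[(iii)] $|d-\e|\le1$ for $r\ge\frac14$, the slices have degree one, and $d=-\e$ at some point of $\cC_{1/2}\times I$ with $r\le\ve\ell^K$.
\end{itemize}
We use the same word after translating in $z$ and rescaling by a factor between $\ell^{-C}$ and $\ell^C$.
\end{definition}

All conclusions below hold on smaller concentric cylinders. Exponents in $\la$ may depend on $K$; explicitly written exponents do not.

We use the following rigidity theorem \cite{BMS} (see also \cite{Top}). If $d:\R^2\to\Sp$ has finite energy and degree one, there is a M\"obius map $Q'$ with
$$\int|\nabla(d-Q')|^2\lesssim\int|\nabla d|^2-8\pi=\int|q|^2 .$$
The Poincar\'e inequality on the sphere, together with $|d|=|Q'|=1$, gives the same bound for $\int|\nabla Q'|^2|d-Q'|^2$.

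Fix a smooth $g_0\ge0$, $g_0\not\equiv0$, which depends on $|\zeta|$ and is supported in $1<|\zeta|<2$. On each slice define
$$X=\frac{\int w\,g_0\,dw}{\int g_0\,dw},\qquad \lambda=\frac{\int(w-X)\,\zeta\,g_0\,dw}{\int g_0\,dw},$$
where $dw$ is area. These formulas return the parameters of $Q_{\lambda,X}$. Write
$$Q=Q_{\lambda,X},\qquad y=w-X,\qquad m=\tfrac12|\nabla_\perp Q|^2=\frac{4|\lambda|^2}{(|y|^2+|\lambda|^2)^2},\qquad N^2=\ve^2+\int|q|^2dw .$$

\begin{lemma}\label{slices}
For a tube, $\ve\la|\lambda|\la\ve$ and $|X|\la\ve$. On every slice,
\begin{gather}
\|\nabla_\perp(d-Q)\|_{L^2}+\sup_{B}\Big(\frac1{|B|}\int_B|d-Q|^2\Big)^{1/2}\la N,\label{rig}\\
|d-Q|+\ve|\nabla_\perp(d-Q)|+\ve|p|+\ve|u|\le\ve^c,\label{point}\\
|\pa(\lambda,X)|\lesssim\|\pa d\|_{L^2}\quad(\pa=\pa_z,\pa_t),\qquad |\pa_z^2(\lambda,X)|\lesssim\|d_{zz}\|_{L^2},\label{param}
\end{gather}
where $B$ ranges over discs of radius at least $\ve^2$. At every time,
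\begin{equation}\label{trace}
\big\||u||\nabla d|\big\|_{L^2}\lesssim\ell^{1/2}\|u\|_{H^1}.
\end{equation}
On a ball where (i), (ii) hold and $|d-\e|\le1$, the estimates \eqref{point} and \eqref{trace} hold with $Q=\e$.
\end{lemma}

\begin{proof}
By (ii), $\int|d-\e|^2dw\la\ve^2$ on every slice. Interpolation in $z$ between $\|q\|_{L^2}\la\ve$ and $\|\pa_z^4q\|_{L^2}\la\ve^{-5}$ gives $N\le\ve^{1/5}$.

Cut off $\zeta$ in the region $\frac12\le r\le1$. This gives a map $\tilde d$ of degree one, equal to $\e$ for $r\ge1$, with $\int|q(\tilde d)|^2\la N^2$. The rigidity theorem gives a M\"obius map $Q'$, which is a rotation of some $Q_{\lambda',X'}$. The gradient bound in (i) gives $\ve\la|\lambda'|$, and the $L^2$ bound on $\tilde d-\e$ gives $|\lambda'|\la\ve$.

The mean of $|\tilde d-Q'|^2$ over $B_{|\lambda'|}(X')$ is $\la N^2$. By the Poincar\'e inequality along a chain of $O(\ell)$ discs, the same holds over every admissible $B$ in a fixed bounded set. Taking $B$ outside the unit disc shows $|Q'(\infty)-\e|\la N$. So \eqref{rig} holds with $Q_{\lambda',X'}$ in place of $Q$, and (i) gives $|d-Q_{\lambda',X'}|\le\ve^c$.

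Consequently $g_0(d)$ is supported in a disc of radius $O(|\lambda'|)$, and $|\lambda-\lambda'|+|X-X'|\la\ve N$. This proves \eqref{rig}. Interpolation with (i) gives \eqref{point}. Differentiating the formulas for $\lambda$ and $X$, and using $|p|^2\le|d_{zz}|$, gives \eqref{param}.

The logarithmic Hardy inequality on slices gives $\int m|u|^2\lesssim\ell\|u\|_{H^1}^2$. The function $|\nabla_\perp(d-Q)|+|p|$ is $\la\ve$ in $L^2$ and $\la\ve^{-1}$ in $L^\infty$, so it is small in $L^3$. This proves \eqref{trace}. It follows that $\|d_t\|_{L^2_{x,t}}\la\ve$. Now \eqref{param} and (iii) give $|X|\la\ve$.

Where $|d-\e|\le1$, the interior estimate for $\bar\pa\zeta$ gives $\|d-\e\|_{H^1}\la\ve$. The last assertion follows in the same way.
\end{proof}

\begin{lemma}\label{second}
Let $D$ be the covariant derivative along $d$. For a tube,
$$\iint\big(|Dq|^2+|d_{zz}|^2\big)\la\ve^2,\qquad \|\pa_t(\lambda,X)\|_{L^2}+\|\pa_z^2(\lambda,X)\|_{L^2}\la\ve .$$
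For $\ve\le s\le\frac12$,
\begin{equation}\label{core}
\|q\|+\|d-Q\|+\|p-Q_z\|\la\ve s^{1/2}\quad\text{in }L^2(\{r\le s\}\times I).
\end{equation}
\end{lemma}

\begin{proof}
Let $J=d\times$, $\cD=D_1-JD_2$ and $\bar\cD=D_1+JD_2$. Then
\begin{equation}\label{dirac}
\cD q+D_zp=\tau,\qquad\bar\cD p=D_zq .
\end{equation}
For compactly supported sections $\xi$,
$$\int|\cD\xi|^2=\int\big(|D_\perp\xi|^2+j|\xi|^2\big),\qquad\int|\bar\cD\xi|^2=\int\big(|D_\perp\xi|^2-j|\xi|^2\big).$$
Square the first equation of \eqref{dirac} and integrate the cross term by parts. It yields $2|D_zq|^2$ and a curvature term $O(|\nabla_\perp d||q||p|^2)$. Since $2j=|\nabla_\perp d|^2-|q|^2$, at each time
\begin{equation}\label{boch}
A^2:=\int\big(|Dq|^2+|D_zp|^2\big)\la\|\tau\|^2+\ve^2+\int\big(|p|^4+|q|^4\big),
\end{equation}
with a larger cylinder on the right.

By (i) and (ii), the quartic term is $\la1$. If $\|\tau\|\ge1$, this gives $A\la\|\tau\|$. If $\|\tau\|\le1$, it gives $A\la1$, and then $\|D_\perp p\|\la1$ by \eqref{dirac}. The inequality $\|f\|_4^4\lesssim\|f\|_2\prod_i\|\pa_if\|_2$, applied to cutoffs of $|p|$ and $|q|$, then bounds the quartic term by $\ell^C\ve(A+\ve)$. The usual iteration over nested cylinders absorbs $A$.

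In both cases $A^2+\|p\|_4^4\la\|\tau\|^2+\ve^2$. This proves the first assertion, and the second follows from \eqref{param}.

The bound for $q$ in \eqref{core} follows from the embedding $H^1\subset L^4$ on slices. By \eqref{rig}, $\|d-Q\|\la\ve s$. Since $\|d_{zz}\|+\|Q_{zz}\|\la\ve$, interpolation in $z$ gives the bound for $p-Q_z$.
\end{proof}

\section{The modulation equations}

Let $r_1=\ell^{-B}$, where $B$ is a large constant. Exponents in $\la$ will not depend on $B$. Let $\chi(r)$ be a fixed decreasing cutoff rescaled so that it equals $1$ for $r\le r_1$ and $0$ for $r\ge2r_1$. Since $|X|\la\ve$, centering $\chi$ at $X$ instead of $0$ changes the expressions below by a relative power of $\ve$.

Let $\langle\cdot\rangle$ be the average in $w$ against the probability measure $-\chi'(r)\,dr\,d(\arg w)/2\pi$, and put $r_2=\exp\langle\log r\rangle$. Write $\cH=\pa_t-\pa_z^2$, and let $\delta_0$ be arc length on the axis $w=0$.

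For functions of $(z,t)$, write $F\simeq G$ if $\|F-G\|_{L^2}\la\ve$ and
$$\Big|\iint(F-G)g\Big|\la\ve r_1^c\|g\|_{C^1}\quad\text{for all compactly supported }g .$$
This relation is preserved under multiplication by functions whose H\"older norm is $\la1$. By Lemma \ref{second}, these include $\lambda/\ve$ and $\ve/\lambda$.

\begin{proposition}\label{mod}
For a tube, with errors $O(\ve^{3/2})$ in $L^1_t((C^2_x)^*)$,
\begin{gather}
(\pa_t-\Delta)n=-4\pi\pa_w(\lambda\delta_0),\label{eqn}\\
u_t-\mu\Delta u+\nabla\Pi=f\delta_0,\label{equ}
\end{gather}
where $f(z,t)$ is horizontal and $\|f\|_{L^2}\lesssim\|\tau\|_{L^2}$. There are a real constant $c_*$ and a smooth matrix $F$ supported in $1\le|w|\le2$, both independent of the tube, such that
\begin{gather}
\Big(\log\frac{r_2}{|\lambda|}-\frac12\Big)\cH\lambda+\frac{\lambda_z^2}{2\lambda}-ic_*\lambda\im\frac{\lambda_t}\lambda\simeq2\langle\pa_{\bar w}n\rangle,\label{eql}\\
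f\simeq4\pi\kappa X_{zz},\qquad X_t\simeq\frac\kappa\mu\log\frac{r_1}{|\lambda|}\,X_{zz}+\int r_1^{-2}F(w/r_1)\,u\,dw .\label{eqX}
\end{gather}
Finally, $|\lambda|\im(\lambda_t/\lambda)\simeq h_0$ for a function with $|h_0|\lesssim\|u(t)\|_{L^\infty}$.
\end{proposition}

\begin{proof}
\emph{Equation \eqref{eqn}.} We have $(\pa_t-\Delta)n=|\nabla d|^2n-\dv(un)$. The terms $|p|^2n$ and $un$ are $\la\ve^2$ in $L^1$. Since $\int j(\tilde d)n(\tilde d)\,dw=\int_{\Sp}n=0$, the integral of $|\nabla_\perp d|^2n$ over a slice is $\la N^2$. Moreover, by \eqref{rig},
$$\int|y|\,\big||\nabla_\perp d|^2n-2m\,n(Q)\big|\,dw\la N^2 .$$
So $|\nabla_\perp d|^2n$ may be replaced by $2m\,n(Q)=-\Delta_\perp n(Q)$. It remains to note that $\|n(Q)-\lambda/w\|_{L^1}\la\ve^2$ and $\Delta_\perp(1/w)=4\pi\pa_w\delta_0$.

\emph{Equation \eqref{equ}.} Put $f=-\kappa\int\chi_0\,\tau\cdot\nabla_\perp d\,dw$, with a cutoff $\chi_0(r)$ at unit scale. The terms $u\otimes u$, $\tau\cdot p$ and $r|\tau||\nabla_\perp d|$ are all $\la\ve^2$ in $L^1$. This gives \eqref{equ}. By the divergence form of the force,
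$$\int\chi_0\,\tau\cdot\pa_id\,dw=\pa_z\int\chi_0\,p\cdot\pa_id\,dw+O\Big(\int_{\nabla\chi_0\neq0}|\nabla d|^2dw\Big),\qquad i=1,2.$$
The region $r\ge r_1$ contributes $\la\ve^2/r_1$. In $r\le r_1$ we use \eqref{rig}, \eqref{core} and $\int Q_z\cdot\pa_iQ\,dw=-4\pi X^i_z$. This proves the first relation in \eqref{eqX}.

\medskip\noindent\textbf{Claim 1.} \emph{Let $v$ be a horizontal field and $\varpi$ a function, supported in $r\le3r_1$ and depending on $(z,t)$ only through $(\lambda,X)$. Suppose that $\dv_\perp v=0$ and, for $i=0,1$,}
$$|\nabla^iv|+\ve|\nabla^i\pa_{\lambda,X}v|\la(|y|+\ve)^{-i},\qquad|\varpi|+\ve|\pa_{\lambda,X}\varpi|\la(|y|+\ve)^{-1}.$$
\emph{Then}
\begin{equation}\label{brink}
\int\big(\mu\nabla_\perp u:\nabla_\perp v+\kappa m\,u\cdot v+\kappa\,Q_t\cdot(v\cdot\nabla Q)\big)dw\simeq0,\qquad\int u\cdot\nabla_\perp\varpi\,dw\simeq0 .
\end{equation}

Test the momentum equation with $gv$, and write $\tau=d_t+u\cdot\nabla d$. The functions $v$, $v_z$ and $v_t$ are $\la r_1$ in $L^2$. So the terms $u_t$ and $u_{zz}$ contribute $\la\ve r_1$. The convective term contributes $\la\ve^2$.

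By \eqref{rig} and \eqref{trace}, replacing $\nabla d$ by $\nabla_\perp Q$ in the elastic term costs $\la\ve^2$. Replacing $d_t$ by $Q_t$ costs $\iint|d-Q||\pa_t(gv\cdot\nabla Q)|\la\ve^2$. Since $\pa_iQ\cdot\pa_{i'}Q=m\delta_{ii'}$, the first relation follows.

The second integral equals $\int\varpi\,\pa_zu_3\,dw$. Integrate by parts in $z$ and use $\int_{r\le3r_1}|u|/(|y|+\ve)\,dw\la r_1\|u\|_{H^1}$. This proves the claim.

\medskip
\emph{The equation for $X$.} Let $\hat m=4(1+|y|^2)^{-2}$ and $\xi\in\R^2$. Let
$$E=\frac1{4\pi\mu}\Big(-\xi\log|y|+\frac{y\,(y\cdot\xi)}{|y|^2}\Big)$$
be the planar Stokeslet. Smooth its stream function in the unit disc, and add a correction given by the Lax--Milgram lemma in the norm $\int(|\nabla v|^2+\hat m|v|^2)$. This produces an even divergence-free field $\hat v$ with
$$-\mu\Delta\hat v+\kappa\hat m\hat v+\nabla\hat\varpi=0,\qquad\kappa\int\hat m\hat v=-\xi .$$
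The second identity follows by testing the correction with constants. Up to a constant, $\hat v$ is the Stokes potential of $-\kappa\hat m\hat v$. Hence $\hat v=E+\text{const}+O(|y|^{-1})$, with corresponding expansions for its derivatives, its pressure and its stream function.

Apply Claim 1 to $\hat v(y/|\lambda|)$, with the stream function and pressure multiplied by $\chi$. The term containing $Q_t$ gives $X_t\cdot\xi$, because $\lambda_t$ drops out by parity. After integration by parts, the other terms are supported where $\nabla\chi\ne0$. There
$$E(y/|\lambda|)=E(y/r_1)-\frac{\xi}{4\pi\mu}\log\frac{r_1}{|\lambda|}.$$
The first summand, with the constant in the expansion of $\hat v$, gives the term containing $F$. The second gives $-(4\pi\mu)^{-1}\log(r_1/|\lambda|)$ times $\mu\int\nabla_\perp u:\nabla_\perp v_1\,dw$, where $v_1$ is the divergence-free cutoff of the constant field $\xi$. Testing \eqref{equ} with $gv_1$ shows that this last expression is $\simeq f\cdot\xi$. This proves \eqref{eqX}.

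\emph{The equation for $\lambda$.} The one-form $\vartheta=\bar\zeta\,d\zeta/(1+|\zeta|^2)^2$ is smooth on $\Sp$, and $|\vartheta|\lesssim|n|$. A direct computation gives
\begin{equation}\label{mob}
\vartheta(\tau)=\pa_z\vartheta(p)+2\pa_w\vartheta(q)-\tfrac14d_3\big(|p|^2+|q|^2\big),\qquad\vartheta(q)=\frac{2\bar\zeta\,\pa_{\bar w}\zeta}{(1+|\zeta|^2)^2}.
\end{equation}
Extend $\vartheta$ smoothly to $\R^3$, and integrate \eqref{mob} against $\ve^{-1}g\chi$.

By \eqref{point} and \eqref{core}, we may discard $|q|^2$, and we may replace $(d,p)$ by $(Q,Q_z)$ in the terms containing $p$. We may also replace $\vartheta_d(d_t)$ by $\vartheta_Q(Q_t)$. Indeed, after one integration by parts in $t$, the error is at most
$$\ve^{-1}\|g\|_{C^1}\|d-Q\|_{L^2(r\le2r_1)}\big(\|d_t\|+\|Q_t\|+\|\vartheta_Q\|\big)\la\ve r_1\|g\|_{C^1}.$$
By \eqref{rig} and \eqref{trace}, we may replace $\vartheta_d(u\cdot\nabla d)$ by $\vartheta_Q(u\cdot\nabla_\perp Q)$.

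Let $L=\log(r_2/|\lambda|)-\frac12$. Terms containing derivatives of $X$ vanish on angular integration. Up to negligible errors,
\begin{gather*}
\int\chi\,\vartheta_Q(Q_t)=2\pi L\bar\lambda\lambda_t,\qquad
\int\chi\,\vartheta_Q(D_zQ_z)=2\pi\bar\lambda\Big(L\lambda_{zz}-\frac{\lambda_z^2}{2\lambda}\Big),\\
\int2\chi\,\pa_w\vartheta(q)=4\pi\bar\lambda\langle\pa_{\bar w}n\rangle,\qquad
\int\chi\,\vartheta_Q(u\cdot\nabla_\perp Q)=-\frac14\int\chi m\,(u\cdot y+i\,u\cdot y^\perp).
\end{gather*}
For the third identity, move $\pa_w$ onto $\chi$, and use \eqref{rig} and \eqref{core} to replace $\bar\zeta$ by $\bar\lambda/\bar w$.

The field $my$ is the gradient of $-2|\lambda|^2/(|y|^2+|\lambda|^2)$. So the real part of the last integral is negligible, by the second relation in \eqref{brink}.

For the imaginary part, let $\varphi$ be the decaying radial solution of $-\mu\Delta\varphi+\kappa\hat m\varphi=\hat m$ in $\R^4$. It is $O(|y|^{-2}\log|y|)$ by the maximum principle. The field $v=\varphi(|y|/|\lambda|)y^\perp$ solves $-\mu\Delta v+\kappa mv=my^\perp$ in the plane. Claim 1 for $\chi v/\ve$ gives
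$$\ve^{-1}\int\chi m\,u\cdot y^\perp\simeq c\,\ve^{-1}\im(\bar\lambda\lambda_t).$$
Multiplying the resulting identity by $\ve/(2\pi\bar\lambda)$ proves \eqref{eql}. The required $L^2$ bounds for its terms follow from Lemma \ref{second}.

The last assertion is Claim 1 for $v=\varphi_0(|y|/|\lambda|)y^\perp/|\lambda|$, where $\varphi_0\ge0$ is a fixed bump function.
\end{proof}

\begin{remark}\label{moll}
Mollify in $(z,t)$, backward in time, at a parabolic scale equal to a small power of $r_1$. By Lemma \ref{second} and the parabolic Sobolev embeddings, $\lambda/\ve$ is H\"older continuous, and $\lambda_z/\ve$ has a positive fractional derivative in $L^4$. Both bounds are $\la1$. So the commutators with the nonlinear terms are $\la\ve r_1^c$ in $L^2$.

Hence the mollified functions satisfy \eqref{eql} and \eqref{eqX} with errors $\la\ve r_1^c$ in $L^2$. Mollification changes $\lambda$ and $X$ by $\la\ve r_1^c$ in $L^\infty$ and in $L^2_tH^1_z$. By the choice of $B$, these errors are smaller than $\ve$ times any prescribed negative power of $\ell$. We call them \emph{negligible}, and use the mollified equations without changing notation.
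\end{remark}

From now on, $R=\ell^{100}$.

\begin{lemma}\label{axis}
Let $|t_*|\le1$. Suppose that the solution is a tube on $\cC_R\times[-R^2,t_*]$, and that its excess after rescaling to unit size is at most $\ve^2\ell^{22}$. If $|X(\pm1,-1)|\le\ve$, then
$$\|X_z\|_{L^2}+\|u\|_{L^2}\lesssim\ve\quad\text{on }\cC_{10}\times[-2,t_*].$$
\end{lemma}

\begin{proof}
Rescale to unit size. By \eqref{param}, \eqref{trace} and \eqref{eqX}, the mollified $X$ is $O(\ve\ell^{12})$ in $W^{2,1}_2$. In particular, $X_z$ has the same bound in $L^6$.

Take cutoffs $\phi,\phi_0$ in $(z,t)$, with $\phi=1$ near the origin and $\phi_0=1$ near the support of $\phi$. Let $\hat u$ solve the Stokes system in $\R^3$ with force $\phi_0f\delta_0$ and zero initial data. The Oseen kernel is $O((|x|+\sqrt t)^{-3})$, so $\hat u$ is $O(\ve\ell^{12})$ in $L^\infty_tL^1_{\rm loc}$.

Mollify $u-\hat u$ in space at the scale $r_1^2$. Up to a negligible error, the result solves the homogeneous Stokes system near the axis, over the support of $\phi$. Its vorticity is caloric, and it is $O(\ve\ell^{12})$ in $L^\infty_tL^1_x$. Hence it is $O(\ve\ell^{12})$ pointwise in the interior. Thus \eqref{eqX} becomes, up to a negligible error,
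$$X_t=AX_{zz}+\cS(\phi_0X_{zz})+O(\ve\ell^{12}),\qquad\Big|A-\frac\kappa\mu\ell\Big|\ls1 .$$
Here $\cS$ is a convolution in $(z,t)$ with kernel $O((|z|+\sqrt t+r_1)^{-3})$. Its norm on every Lebesgue space is $\ls1$. The commutator $[\phi,\cS]$ has kernel $O((|z|+\sqrt t)^{-2})$, so it maps $L^2$ to $L^6$.

It follows that $(\pa_t-A\pa_z^2-\cS\pa_z^2)(\phi X)$ is the sum of a term $O(\ve\ell^{13})$ in $L^6$ and a negligible term in $L^2$. This operator is a perturbation of $\pa_t-(\kappa\ell/\mu)\pa_z^2$ of relative size $\ls\ell^{-1}$. Maximal regularity in $L^6$ and in $L^2$ gives $\phi X=X^1+X^2$, where $\|X^1\|_{W^{2,1}_6}\lesssim\ve\ell^{13}$ and $X^2$ is negligible in $W_2^{2,1}$.

So $X^1_z$ varies by $O(\ve\ell^{13}R^{-1/2})$ on the cylinder of size $10/R$. The normalization of $X$ now gives the bound for $X_z$.

Near the origin, $f$ is $O(\ve\ell^{13})$ in $L^6$, up to an error whose contribution to $\hat u$ is negligible in $L^2$. The kernel bound shows that the remaining part of $\hat u(w,\cdot)$ is $O(\ve\ell^{13}|\log r|)$ in $L^6_{z,t}$ there. H\"older's inequality on the small cylinder gives $R^3\iint|u|^2\ls\ve^2\ell^{26}/R$. This is the bound for $u$ in the original units.
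\end{proof}

\section{The dynamics of the neck}

\subsection{The profiles}

Put
$$\beta=\frac1{2\ell},\qquad a=\frac{\pi^{3/2}}{4\ell^2},\qquad P_0=a+iz,\qquad U_*=P_0+\beta P_0\log P_0 .$$
Powers and logarithms are principal branches. The function
$$\Lambda_*=P_0+\beta\Big(P_0\log\frac r2+\sqrt{P_0^2-r^2}\,\arccosh\frac{P_0}r\Big)$$
solves $\Lambda_{rr}-\Lambda_r/r+\Lambda_{zz}=0$ and equals $U_*$ on the axis. Hence $n_*=\Lambda_*/w$ is a static solution of \eqref{eqn} with $\lambda=U_*$. Also,
\begin{equation}\label{flux}
2\pa_{\bar w}n_*=-\beta\,\frac{\arccosh(P_0/r)}{\sqrt{P_0^2-r^2}},\qquad
2\langle\pa_{\bar w}n_*\rangle=-\frac\beta{P_0}\log\frac{2P_0}{r_2}+\text{negligible}.
\end{equation}

Define $\Theta_*(z)$ by
$$-\Theta_*''=\frac\beta\ell\,\frac{\frac12-\log2-i\arg P_0}{P_0},\qquad\Theta_*(0)=0,\quad\Theta_*'(0)=i .$$
Then $\Theta_*=iz+a^2\Gamma(z/a)$, where $\Gamma''(s)=\pi^{-1/2}|s|^{-1}+ic/s+O(s^{-2})$ as $|s|\to\infty$. So $|\Theta_*-iz|\ls a|z|$ for $|z|\le 3R$. For fixed $\theta\in(0,1)$,
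\begin{equation}\label{scale}
\theta^{-1}\Theta_*(\theta z)=\Theta_*(z)+a\big(\pi^{-1/2}|z|+icz\big)\log\theta+O_*(a^2),
\end{equation}
where $O_*$ corresponds to $\ls$.

Let $G_s$ be the heat kernel on $\R$. For $t<0$, put
\begin{gather*}
W(z,t)=-\frac1{\sqrt\pi}\int_0^\infty\frac{G_s(z)}{s-t}\,ds,\\
V(z,t)=\sqrt{-t}-\frac{|z|\log(-t)}{2\sqrt\pi}+\int_0^{|z|}(|z|-s)W(s,t)\,ds .
\end{gather*}
Then $V_t=W<0$, $V(z,t)=O(|z|\log|z|)$ as $|z|\to\infty$, and
\begin{equation}\label{quench}
\cH V=\frac2{\sqrt\pi}\,\delta(z)\log V(0,t),\qquad
\theta^{-1}V(\theta z,\theta^2t)=V(z,t)-\frac{|z|\log\theta}{\sqrt\pi}.
\end{equation}
The terms in $|z|\log\theta$ cancel between \eqref{scale} and \eqref{quench}.

For small $\alpha\in(0,\frac1{200})$, let $\omega(z)=(1+|z|)^{1+\alpha}$ and $\omega_R(z)=\omega(z)e^{(|z|-R/2)_+}$. We use the same notation with $x$ in place of $z$.

\begin{lemma}\label{lin}
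There is such an $\alpha$ for which the following holds. Suppose that
$$\cH\psi=\frac2{\sqrt{-\pi t}}\,\delta(z)\re\psi(0,t)\quad(-1<t<0),\qquad|\psi(\cdot,-1)|\le\omega_R .$$
Then there are $b_1,b_2\in\R$ and $b_3\in\C$, of size $O(1)$, such that
$$|\psi-b_1W-ib_2-b_3z|\lesssim(|z|+\sqrt{-t})^{1+\alpha}\qquad(|z|\le R/2,\ -\tfrac12\le t<0).$$
\end{lemma}

\begin{proof}
In the variables $s=z/\sqrt{-t}$ and $-\log(-t)$, the real part evolves by minus the operator
$$-\pa_s^2+\frac s2\pa_s-\frac2{\sqrt\pi}\delta .$$
This operator is self-adjoint in $L^2(e^{-s^2/4}ds)$ and has discrete simple spectrum. The function $W(s,-1)$ has no zeros and has eigenvalue $-\frac12$. The function $s$ has one zero and has eigenvalue $\frac12$. By Sturm's theorem, all other eigenvalues exceed $\frac12$. For the imaginary part, the eigenvalues are $0,\frac12,1,\dots$

Remove the four lowest modes. The remainder is $O((-t)^{1/2+\alpha})$ in the weighted space, for some $\alpha>0$. By local regularity it has the same bound at $z=0$.

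On each half-line the remainder is caloric. The pointwise boundary $C^{1,\alpha}$ estimate at $(0,0)$ writes it as $c_\pm z+O((|z|+\sqrt{-t})^{1+\alpha})$. The decay in the weighted space forces $c_\pm=0$. For $|z|\ge1$ the bound follows from the Gaussian kernel.
\end{proof}

\subsection{One step in scale}

For a tube, put
$$U=\lambda/\ve,\qquad\Theta=U^{1-\beta},\qquad v=(\Theta-\Theta_*)/a .$$
Let $\|F\|_*$ be the supremum of $\omega(x')^{-1}|\iint Fg|$ over $|x'|\le R$ and test functions $g$ supported in $B_1(x')\times(-2,-1)$ with $\|g\|_{C^3}\le1$. We say that the solution is \emph{in position} if
\begin{equation}\label{pos}
|v-V|\le\eta\,\omega\quad(|z|\le R,\ -2\le t\le-1),\qquad\|n/\ve-n_*\|_*\le\ell^{-3/2}.
\end{equation}
We choose first $\theta$, then $\eta$, then $\ve$ sufficiently small.

\begin{proposition}\label{step}
Let $-1\le t_*\le-\theta^2/2$. Suppose that the solution is in position, is a tube on $\cC_{2R}\times[-2,t_*]$, and satisfies $|U-iz|\le|z|/2$ for $R/2\le|z|\le R$.
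\begin{itemize}
\item[(i)] For $|z|\le R/2$ and $-1\le t\le t_*$, we have $|v-V|\le C(\theta)\eta\,\omega$. In particular $|U|\approx a+|z|$, and $U=iz(1+o(1))$ for $|z|\ge\theta/4$.
\item[(ii)] The solution at time $-1$ determines numbers $T'=O(\eta)$, $z'=O(a)$ and $\ve'=\ve\theta^\beta(1+O(a))$ with the following property. Suppose $t_*=T'-\theta^2$. Move $(z',T')$ to the origin and rescale by $\theta$. Rotate the target about $\e$ by a suitable angle $O(a)$, and tilt it by an angle $O(\ve)$. Then \eqref{pos} holds for $\ve'$, with both right sides halved.
\item[(iii)] If $t_*\ge-\frac12$, then $\sup_{-1\le t\le-1/2}\|u(t)\|_{L^\infty}\gtrsim\ve a$.
\end{itemize}
\end{proposition}

\begin{proof}
By continuity we may assume $|v-V|\le10^{-2}\theta\,\omega_R$ for $|z|\le R$, provided that we improve this bound. Then
\begin{equation}\label{sup}
|U|\approx|\Theta|\approx a+|z|,\qquad\re\Theta(0,t)\approx a,\qquad|U-U_*|+|\Theta-iz|\ls a\,\omega_R .
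\end{equation}

Define
$$\|F\|_Y=\sup_{z'}\omega_R(z')^{-1}\|F\|_{L^{5/3}(\{|z-z'|\le1\})},$$
where the norm is over space and time. Let $\|F\|_{Y^2}$ be the sum of the $Y$ norms of $F,F_z,F_{zz},F_t$. The heat equation has maximal regularity in $Y$, and its Duhamel operator maps $Y$ to $\omega_RL^\infty$. Note that $\|1/P_0\|_Y\approx\ell^{4/5}$.

We cut off everything in the region $3R/4\le|x|\le R$. The commutators are $\la1$, while the weight there exceeds $e^{R/4}$. They are therefore negligible and will not be displayed.

\medskip
\emph{Step 1: the outer field.} Let $\cP[F]$ be the causal solution of $(\pa_t-\Delta)\cP=-4\pi\pa_w(F\delta_0)$. The heat kernel gives $2\langle\pa_{\bar w}\cP[F]\rangle=-\cH\cK F$. Here $\cK$ is convolution with $k(t)G_t(z)$, where
$$k(t)=\frac{\langle e^{-r^2/4t}\rangle}{2t},\qquad\int_0^2\big(k+t|k'|\big)\,dt\ls1 .$$
Thus $\cK$ has norm $\ls1$ on $Y$ and on $\omega_RL^\infty$. So does the commutator of $\cH\cK$ with a smooth function of $t$.

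Let $\tilde U$ be $U-U_*$ times a cutoff in time which vanishes near $-2$ and equals $1$ for $t\ge-\frac74$. By \eqref{eqn}, up to a negligible error,
\begin{equation}\label{outer}
n/\ve=n_*+\cP[\tilde U]+h,
\end{equation}
where $h$ is caloric for $t>-\frac74$. By \eqref{pos} and \eqref{sup}, $h$ and its derivatives are $O(\ell^{-3/2}\omega_R)$ for $t\ge-\frac{13}8$. Equations \eqref{eql} and \eqref{flux} now give
\begin{equation}\label{red}
\ell\Big(\cH U+\beta\frac{U_z^2}U\Big)=\Big(\log\frac{|U|}{r_2}+\frac12\Big)\cH U-\frac\beta{P_0}\log\frac{2P_0}{r_2}-\cH\cK\tilde U+O(|U_t|),
\end{equation}
with an error $O(\ell^{-3/2})$ in $Y$.

\medskip
\emph{Step 2: two regularity estimates.} On each unit interval in $z$, we have $\sup|\tilde U|\ls\inf|U|$ by \eqref{sup} and the hypothesis on $R/2\le|z|\le R$. The inequality
$$\|F_z^2\|_{L^{5/3}}\lesssim\|F\|_{L^\infty}\|F\|_{W^{2,5/3}}$$
therefore bounds $\tilde U_z^2/U$ linearly in terms of $\tilde U$.

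Multiply \eqref{red} by a cutoff $\phi(t)$ supported in $t>-\frac{13}8$. Since $\cH U_*=\beta/P_0$, maximal regularity gives
$$\|\phi\tilde U\|_{Y^2}\ls\ell^{-1}\big(\ell^{4/5}+\|\phi\tilde U\|_{Y^2}\big)+a .$$
Hence $\|\phi\tilde U\|_{Y^2}\ls\ell^{-1/5}$, and the right side of \eqref{red} is $\ls\ell^{-1/5}$ in $Y$. Now use the identity
\begin{equation}\label{cone}
\cH\Theta=(1-\beta)U^{-\beta}\big(\cH U+\beta U_z^2/U\big),\qquad U^{-\beta}=1+O_*(\beta).
\end{equation}
Together with \eqref{sup} and a further time cutoff, it gives
\begin{equation}\label{reg}
\|\Theta-iz\|_{Y^2}+\|U_t\|_Y\ls\ell^{-6/5}\qquad\text{for }t\ge-\tfrac54 .
\end{equation}

Let $P=\Theta(0,t)+iz$. Near $z=0$ we have $|\Theta-P|\le|z|\sup|\Theta_z-i|$. This supremum is $\ls\ell^{-6/5}$ in $L^{5/3}_t$, by \eqref{reg}. Treating $(\Theta_z-i)^2/\Theta$ by the interpolation inequality above, we obtain
\begin{equation}\label{force}
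\Big\|\cH U-\frac\beta P\Big\|_Y+\Big\|\frac\beta P\log\Big|\frac UP\Big|\Big\|_Y\ls\ell^{-6/5}.
\end{equation}

\medskip
\emph{Step 3: the equation at second order.} Insert \eqref{reg} and \eqref{force} in \eqref{red}, and use \eqref{cone}. Put $\Phi(P)=(\log(|P|/r_2)+\frac12)/P$. By the definition of $\Theta_*$,
$$\cH\big(\Theta-\Theta_*+\ell^{-1}\cK\tilde U\big)=\frac\beta\ell\big(\Phi(P)-\Phi(P_0)\big)+O_*(\ell^{-11/5})\quad\text{in }Y .$$
For $s>0$, the symmetric integrals over $\R$ satisfy
$$\int\frac{dz}{s+iz}=\pi,\qquad\int\frac{\log|s+iz|}{s+iz}\,dz=\pi\log2s .$$
Since $\re P=a\re v(0,t)$ and $|\im\Theta(0,t)|\lesssim a$, it follows that
$$\Phi(P)-\Phi(P_0)=\pi\,\delta(z)\log\re v(0,t)+\pa_zF_1,\qquad|F_1|\ls\frac a{a+|z|}.$$
Here $\|F_1\|_{L^2_z}\ls\ell^{-1}$, and $\|\pa_zG_t\|_{L^2}\approx t^{-3/4}$ is integrable in time. Also $|\ell^{-1}\cK\tilde U|\ls\ell^{-1}a\,\omega_R$ and $\pi\beta/\ell=2a/\sqrt\pi$. Therefore $v$ satisfies the Duhamel formula, starting from $t=-1$, for
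\begin{equation}\label{veq}
\cH v=\frac2{\sqrt\pi}\,\delta(z)\log\re v(0,t),
\end{equation}
with an error $O_*(\ell^{-1/5})\,\omega_R$.

Compare \eqref{veq} with \eqref{quench}. At $z=0$ we get a Volterra equation with kernel $O((t-t')^{-1/2})$. Gronwall's inequality gives $|v-V|\le C(\theta)\eta\,\omega_R$. This improves the continuity assumption and proves (i). It also gives
$$|v-V-\eta\psi|\le\big(C(\theta)\eta^2+o(1)\big)\,\omega_R,$$
where $\psi$ is the solution in Lemma \ref{lin} with $\eta\psi=v-V$ at $t=-1$.

\medskip
\emph{Step 4: rescaling.} Set $T'=-\eta b_1$ and $z'=-a\eta b_2$. These shifts absorb the first two modes in Lemma \ref{lin}. By \eqref{scale} and \eqref{quench}, for $-2\le t\le-1$ and $|z|\le2R$,
$$\theta^{-1}\Theta(z'+\theta z,T'+\theta^2t)=(1+ab)\big(\Theta_*+aV+aF_2\big).$$
Here $b\in\C$ is bounded, and
$$|F_2|\le\big(C\theta^\alpha\eta+C(\theta)\eta^2+o(1)\big)\,\omega .$$

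Let $\ve'$ be the modulus of $\ve\big(\theta^\beta(1+ab)\big)^{1/(1-\beta)}$, and remove its argument by a rotation about $\e$. Replacing $\ve$ by $\ve'$ changes $\beta$ by $O(\ell^{-3})$, and changes $a$ by a factor $1+O(\ell^{-2})$. These changes alter $v$ by $o(1)\,\omega$. The first half of \eqref{pos} follows, with $\eta/2$.

In \eqref{outer}, the explicit formula for $\Lambda_*$ gives
$$n_*(\theta x)=(1+\beta\log\theta)\,n_*(x)+O_*(a)$$
in the norm $\|\cdot\|_*$. The rescaled $\cP[\tilde U]$ is $O_*(a)$ in this norm. After subtraction of a constant, the rescaled $h$ is at most $C\theta\ell^{-3/2}\omega$. A tilt of the target removes this constant. This proves (ii).

For (iii), note that on $1\le z\le2$,
$$(1-\beta)\arg U=\frac\pi2-\frac{\re\Theta_*+a\re v}z+O_*(a^2).$$
Take a test function $g\ge0$ supported there, with $-1<t<-\frac12$. Since $V_t<0$ and $|v-V|\lesssim\eta$ in this region, $|\iint g\,\pa_t\arg U|\gtrsim a$. The last assertion of Proposition \ref{mod} now gives (iii).
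\end{proof}

\section{Stable blow-up and proof of Theorems \ref{main} and \ref{hmf}}

\subsection{The initial data}

We start at time $-1$. Fix a small $\ve=\ve_0$, and then a number $D$ which is large in terms of $\ve_0$.

The function $V(\cdot,-1)$ has bounded second derivative. Let $V^\flat$ be its mollification at the scale $a$, and put $U_0=(\Theta_*+aV^\flat)^{1/(1-\beta)}$. Let $\tilde U_0$ be $U_0-U_*$, cut off between $|z|=2R$ and $|z|=3R$. The function
$$\tilde\Lambda(r,z)=\int\frac{r^2\,\tilde U_0(z')}{2(r^2+(z-z')^2)^{3/2}}\,dz'$$
solves the same equation as $\Lambda_*$ and equals $\tilde U_0$ on the axis.

Let $\Lambda_0-P_0$ be $\Lambda_*-P_0+\tilde\Lambda$, cut off at $|x|\approx R^{10}$. Then replace $r$ by $(r^2+\ve^2)^{1/2}$, so that $\Lambda_0$ is smooth. We have $|\nabla\Lambda_0|\lesssim1$ and $\pa_z\Lambda_0=i+o(1)$.

Choose smooth nonnegative radial functions $k_1,k_2$ of $x/D$ as follows. The function $k_1$ equals $1$ on $B_{2D}$ and vanishes outside $B_{3D}$. The function $k_2$ vanishes exactly on $\overline{B}_D$ and equals $1$ outside $B_{2D}$. Define the model director by
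$$\zeta=\Psi_1/\Psi_2,\qquad\Psi=(k_1\ve\Lambda_0-Dk_2,\ k_1w).$$
The map $\Psi$ does not vanish, and $\Psi/|\Psi|$ takes the value $(1,0)$ exactly once, transversally. So the model has Hopf invariant $\pm1$. It equals $-\e$ outside $B_{3D}$.

For $1\le\rho\le D/4$, rescale the model by $\rho$. Then
$$\int_{\cC_2}\big(|p|^2+|q|^2+|d-\e|^2\big)\lesssim\ve^2\ell .$$
By equivariance, $X=0$ and $f=0$.

Make $\bar d$ constant in a ball of radius $2s$ about $x_0$, and insert a rotated copy of the model, scaled to fit in the ball of radius $s$. This changes $\bar d$ by $O(s^{1/2})$ in $H^1$. In the units of the model, $\bar u$ tends to zero with all derivatives as $s\to0$. In those units $|\nabla^id|\le C(\ve_0)D^{-i}$ for $|x|\gtrsim D$.

We choose $s$, and then $\mathcal U$, last. So we may assume that $u(-1)$, and the difference between $d(-1)$ and the model on $B_{3D}$, are as small in $C^7$ as we wish.

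For the first few scales we need the functions $\lambda,X,f,n,u$ at times before $-1$. We extend them constantly in time. Equations \eqref{eqn}, \eqref{equ} and \eqref{eqX} then hold for $t<-1$ and $|x|\le R^5$, with admissible errors. The proof of Lemma \ref{axis} uses nothing else about those times.

Condition \eqref{pos} holds with $V(\cdot,-1)$ in place of $V$. Since $\|(\Theta_*+aV^\flat)''\|_Y\ls\ell^{-6/5}$, equation \eqref{red} holds for $t<-1$ with an extra error $O_*(\ell^{-1/5})$ in $Y$. This is of the size of the other terms in Step 2, and Step 3 uses the equation only for $t\ge-1$. Hence Proposition \ref{step} also applies to the first step.

\subsection{The continuity argument}

Let $\rho_k=\theta^k$ for $k\ge k_0$, where $\rho_{k_0}\approx\theta D/100$. To each $k$ we attach a \emph{frame}. It consists of a rigid motion of $\R^3$, a rotation of $\Sp$, a time origin $T_k$, and a number $\ve_k$. Applying the frame and rescaling by $\rho_k$ gives the \emph{$k$-units}. Let $\cC^k$ be the set which is $\cC_1$ in these units, and put $\ell_k=|\log\ve_k|$.

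For $k\le0$ we use the initial frame, and $t_k$ is the initial time. For $k\ge1$, let $t_k=T_k-\rho_k^2$. Frame $k+1$ is obtained from frame $k$ by Proposition \ref{step}(ii), followed by the small rigid motion that puts the points $(X(\pm1,-1),\pm1)$ on the axis. Write
$$\cA_k=\big(\cC^k\times[t_k,t_*]\big)\setminus\big(\cC^{k+1}\times[t_{k+1},t_*]\big).$$

Suppose that the solution is smooth up to time $t_*$. Suppose also that the following bounds hold, in $k$-units, for every $k$ with $t_k\le t_*$.
\begin{itemize}
\item[(B1)] The excess on $\cC^k\times[t_k,t_*]$ is at most $\ve_k^2\ell_k^{20}$.
\item[(B2)] On $\cA_k$ we have $|\nabla d|+|u|\le\ell_k^3/\ve_k$. Moreover $|d-\e|\le\frac12$ at the points of $\cA_k$ with $r\ge\theta^2$.
\item[(B3)] For $\theta/2\le|z|\le1$ and $t\ge t_k$, we have $|X|\le\ve_k\ell_k^{12}$ and $|\lambda-i\ve_kz|\le\ve_k|z|/4$.
\item[(B4)] Outside $\cC^{k_0}$, in the original units, $|\nabla d|+|u|\le C_0/D$. Here $C_0=C_0(\ve_0)$ is at least twice the initial bound.
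\end{itemize}
We shall improve all four bounds. Since they control $\|u\|_\infty+\|\nabla d\|_\infty$, the solution and the frames then continue through every $t_k$. We first record four consequences.

\emph{Regularity.} A bound $|\nabla d|+|u|\le M$ on a parabolic cylinder of size $1/M$ gives $|\nabla^id|+|\nabla^{i-1}u|\lesssim M^i$ in its interior. To see this, alternate Schauder estimates in space for $d$ with those for the vorticity, as in \cite{Ser}. No bound on the pressure is needed. Near the initial time we use the bounds on the data. So (B2) implies Definition \ref{tube}(i).

\emph{Energy.} The slices keep degree one, by (B2). The identity $|\nabla d|^2=|p|^2+|q|^2+2j$ and (B1) then give $\int_{\cC^k}|\nabla d|^2\lesssim\rho_k$.

\emph{Changes of frame.} By \eqref{param} and (B1), consecutive axes differ by an angle $O(\ve_k\ell_k^{10})$. By \eqref{point} and the H\"older continuity of $\lambda$ and $X$, the rigid motion above changes $\lambda/\ve$ and $n/\ve$ by a power of $\ve$, in the norms of \eqref{pos}. So the solution is in position in every frame with $k\ge1$, and $|X(\pm1,-1)|\le\ve_k$.

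Across $O(\log\ell_k)$ steps, $\ve_k$ changes by a factor $1+o(1)$ and the phase by $o(1)$. The other angles change by $O_*(\ve_k\ell_k^{10})$. A rotation of space by an angle $\varsigma$ changes $p$ and $q$ by $O(\varsigma|\nabla d|)$. Hence, in $k$-units, the rescaled excess on $\cC_{10R}$ is at most $\ve_k^2\ell_k^{22}$ whenever this cylinder lies in $\cC^{k_0}$. On $\cC_{10}$ the excess is $O(\ve_k^2\ell_k^{20})$ for $k>k_0$.

\emph{Freezing.} Let $i$ be the largest integer with $\theta^{-i}\le\ell_k^{100}/100$. We call $t_{k+i}$ the \emph{freezing time} of scale $k$. In $k$-units, the time which remains after it is $O(R^{-2})$.

Before the freezing time, the solution is a tube on $\cC_{2R}\times[-R^2,t]$, with a constant $K$ independent of $k$. (For the first scales, the time interval begins at the initial time.) After the freezing time, it is still a tube near every point of the axis with $\theta/2\le|z|\le5$. In particular, by (B3) at the scales comparable to $R\rho_k$, Proposition \ref{step} applies at every step.

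\subsection{Improvement of the bounds}

\emph{The exterior.} Outside $\cC^{k_0+1}$, regularity gives $|d_t|\le C(\ve_0)D^{-2}$ and $|u_t|\le C(\ve_0)D^{-3}$. For the second bound, write $\nabla\Pi$ in terms of $u\otimes u$ and the Ericksen stress, with a kernel $O(|x|^{-4})$. The energy in $\cC^{k_0}$ is $O(D)$, and (B4) controls the rest.

The elapsed time is at most $2$. By interpolation, $\nabla d$ and $u$ change by at most $C(\ve_0)D^{-2}$ in this region. For $D$ large this improves (B4), and also (B2) and (B3) for $k=k_0$.

From now on, $k>k_0$ unless stated otherwise. We work in $k$-units and drop the index.

\medskip
\emph{Improvement of (B3).} Before freezing, the bound for $\lambda$ follows from Proposition \ref{step}(i), applied at the step which contains the given time. After freezing, \eqref{param} and \eqref{trace} give, on this range of $z$,
$$\|\pa_t(\lambda,X)\|_{L^2_{z,t}}+\sup_t\|\pa_z(\lambda,X)\|_{L^2_z}\lesssim\ve\ell^{11}.$$
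So $\lambda$ and $X$ change by only $O(\ve\ell^{11}R^{-1/2})$ in the remaining time. The same derivative bounds before freezing, with the normalization of the axis, give $|X|\lesssim\ve\ell^{11}$.

\medskip
\emph{Improvement of (B2).} On $\cA_k$ we have $|\lambda|\gtrsim\ve a$, by Proposition \ref{step}(i) and (B3). Near the axis, \eqref{point} gives $|\nabla d|+|u|\lesssim\ell^2/\ve$. It also gives $|d-\e|\le\ve^c$ for $r\ge\theta^2$. Away from the axis, use the last assertion of Lemma \ref{slices}.

\medskip\noindent\textbf{Claim 2.} \emph{On $\cC_3$, and for $-2\le t\le t_*$ within the interval of existence,}
$$\iint\big(|u|^2+|d-\e|^2\big)\lesssim\ve^2\ell^2,\qquad\iint\big(|p|^2+|q|^2\big)\lesssim\ve^2\ell^{11}.$$

The times after freezing contribute $O(R^{-2}\ve^2\ell^{20})$. Consider the earlier times. Lemma \ref{axis} gives $\|u\|+\|X_z\|\lesssim\ve$.

On $\cC_R\times[-R^2,t]$ we have $|\lambda|\lesssim\ve(1+|z|+|t|^{1/2})$, by (B3) and Proposition \ref{step}(i). By \eqref{eqn}, $n$ is the sum of three terms: the potential $\cP$ of a cutoff of $\lambda$, a caloric function, and an error which is weakly $O(\ve^{1+c})$.

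On $\cC_4$ the potential is $O_*(\ve/r)$, as one sees by summing over dyadic parabolic shells. The caloric function is $O(\ve\ell^{12})$ at scale $R$, so it is constant on $\cC_4\times[-2,t]$ up to $o(\ve)$. This constant is $O_*(\ve)$ by \eqref{pos}, or by the initial data if $k\le0$.

On $r\ge r_1$ we have $\|n\|_{H^1_{x,t}}\la\ve/r_1$, so the weakly small error is negligible in $L^2$ there. On $r\le r_1$ we use \eqref{core}. Together these give $\|d-\e\|_{L^2(\cC_4)}\lesssim\ve\ell$ in space and time.

Now integrate the real part of \eqref{mob} against a cutoff $\phi$ which is independent of $w$ near the axis. We find
$$\iint\phi\,d_3\big(|p|^2+|q|^2\big)\lesssim\|n\|\big(\|\tau\|+\|p\|+\|q\|\big)\lesssim\ve^2\ell^{11}.$$
For $r\ge r_1$ we have $d_3\ge\frac12$. For $r\le r_1$, \eqref{core} shows that $q$ and $p-Q_z$ are negligible. Moreover,
$$\int_{r\le r_1}|Q_z|^2dw\lesssim\ell|\lambda_z|^2+|X_z|^2,\qquad
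\int_{r\le r_1}Q_3|Q_z|^2dw\ge c\ell|\lambda_z|^2-C|X_z|^2 .$$
Since $\|X_z\|\lesssim\ve$, the claim follows.

\medskip
\emph{Improvement of (B1).} We have $\frac12\pa_t(|p|^2+|q|^2)=p\cdot D_zd_t+q\cdot\bar\cD d_t$. Combine this with \eqref{dirac} and the momentum equation. For a cutoff $\phi$ between $\cC_1$ and $\cC_2$, we get
\begin{multline}\label{energy}
\frac12\frac d{dt}\int\phi\big(|u|^2+\kappa|p|^2+\kappa|q|^2\big)+\int\phi\big(\mu|\nabla u|^2+\kappa|\tau|^2\big)\\
\lesssim\int_{\cC_2\setminus\cC_1}\Big((|p|+|q|)|d_t|+|u|^2+|u|^3+|\Pi-\bar\Pi(t)||u|\Big).
\end{multline}
The region on the right avoids the neck. So \eqref{trace} gives $\|d_t\|_{L^2_{x,t}}\lesssim\ve\ell^{11}$ there. Also $\||u|^2\|_{L^2_{x,t}}\lesssim\ve$, because $u$ is small in $L^3_x$ by \eqref{point}.

For the pressure, split the force in $\Delta\Pi=-\dv(\kappa(\nabla d)^T\tau+u\cdot\nabla u)$ by cutoffs.
\begin{itemize}
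\item The part supported in $\cC_3\setminus\cC_{1/2}$ is $O(\ve\ell^{11})$ in $L^2_tH^{-1}_x$, by \eqref{trace} and duality.
\item The rest of the elastic force in $\cC^{k_0}$ lies at a positive distance. Use the kernel $O(|x|^{-3})$ and the bound $\|(\nabla d)^T\tau\|_{L^1}\le\|\nabla d\|\|\tau\|$ at each scale. Its contribution to $\nabla\Pi$ in $L^2_tL^\infty_x$ is
$$\lesssim\sum_{i\ge0}\theta^{2i}\ve_{k-i}\ell_{k-i}^{10}\lesssim\ve\ell^{10}.$$
The contribution of $u\otimes u$ is smaller.
\item The exterior contributes at most $C(\ve_0)(\rho_k/D)^3$ pointwise to $\nabla\Pi$. In $k$-units the time interval has length $O(\min(1,\rho_k^{-2}))$. So this contribution is at most $\ve_k$ in $L^2_t$, for $D$ large.
\end{itemize}
Hence $\|\Pi-\bar\Pi\|_{L^2_{x,t}}\lesssim\ve\ell^{11}$ on $\cC_2\setminus\cC_1$. By Claim 2, the time integral of the right side of \eqref{energy} is $O(\ve^2\ell^{17})$.

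If $k\ge1$, integrate \eqref{energy} from a time in $[-2,-1]$ chosen by Claim 2. If $k\le0$, integrate from the initial time. Finally,
$$\frac d{dt}\int\phi|d-\e|^2=\int\big(2\phi\,(d-\e)\cdot\tau+|d-\e|^2u\cdot\nabla\phi\big)$$
controls the remaining term of the excess. We obtain $\cE\lesssim\ve^2\ell^{17}$, which improves (B1).

For $k=k_0$, the right sides involving $\nabla\phi$ are bounded pointwise by $C(\ve_0)$, and the time interval has length $O(D^{-2})$. So the same conclusion holds.

At the moment $t_k$ when a new frame is introduced, these estimates use only \eqref{pos} and the bounds for earlier frames. Thus (B1)--(B3) hold for the new frame, in improved form, from the start. This closes the continuity argument.

\subsection{Conclusion}

\noindent\textbf{Proof of Theorem \ref{main}.} The times $t_k$ increase to a limit $T$, with $T-t_k\approx\rho_k^2$. The cylinders $\cC^k$ shrink to a point $x_*$. By Proposition \ref{step}(ii),
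$$\ell_{k+1}=\ell_k+\frac{|\log\theta|}{2\ell_k}+O(\ell_k^{-2}).$$
Hence $\ell_k^2=k|\log\theta|+O(\sqrt k)$, that is,
$$\ell_k=\sqrt{|\log\rho_k|}+O(1).$$
For $t\in[t_k,t_{k+1}]$, Proposition \ref{step}(i) shows that the smallest thickness of the tube is comparable to
$$\ve_k\,\ell_k^{-2}\rho_k\approx\sigma(T-t).$$

Estimate \eqref{point} now gives (b). For (c), center at the point $(X(0,t),0)$ and rescale by $|\lambda(0,t)|$. By \eqref{param}, $\lambda$ and $X$ vary by $o(|\lambda|)$ on that scale, so (c) also follows from \eqref{point}. Proposition \ref{step}(iii) gives $\|u\|_\infty\gtrsim\ve_k\ell_k^{-2}/\rho_k$ at some time in each step. This is (d).

A compact set avoiding $x_*$ meets only finitely many $\cC^k$. So the bounds in (a) follow from (B2), (B4) and interior regularity. By (B2) and (B3), in every $\cC^k$ the map $d(T)$ takes values close to both poles of frame $k$. Hence it is discontinuous at $x_*$. Returning to the original scale, with $s$ small, gives $T<\delta$ and $x_*\in B_\delta(x_0)$. \qed

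\medskip
\noindent\textbf{Proof of Theorem \ref{hmf}.} Set $u=0$, and delete the momentum equation and the pressure throughout. Equation \eqref{eql} holds with $c_*=0$.

The computation of $f$ in Proposition \ref{mod} gives $\int\chi_0\tau\cdot\nabla_\perp d\,dw\simeq-4\pi X_{zz}$. Since $\tau=d_t$, the replacement of $d$ by $Q$ in Claim 1 shows that the same integral is $\simeq-4\pi X_t$. So \eqref{eqX} is replaced by $X_t\simeq X_{zz}$. Lemma \ref{axis} then follows from interior estimates for the heat equation. Inequality \eqref{energy} holds with $\kappa=1$ and $u=0$, and the rest of the proof is unchanged. \qed

\end{document}
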